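# Global cold-ion flows without spatial decay, and the KP-II limit for all time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove global regularity and scattering for small irrotational solutions of the pressureless ion Euler–Poisson system in dimensions two and three. The data need only be small in the translation-invariant space $H^N\cap\dot H^{-1/2}$. In two dimensions this space is critical for the Kadomtsev–Petviashvili scaling. We deduce that, for small KP-II data, the long-wave limit holds uniformly for all time.

## 1. Introduction

We study the cold-plasma system of Lannes, Linares and Saut [LLS], without magnetic field:
$$
\partial_tn+\operatorname{div}((1+n)v)=0,\qquad \partial_tv+v\cdot\nabla v+\nabla\phi=0,\qquad -\Delta\phi+e^\phi-1=n. \tag{1.1}
$$
Two basic questions are whether small solutions stay smooth forever, and for how long the long-wave models describe them.

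**Previous results.** Local well-posedness in $H^{s-1}\times H^s$, $s>d/2+1$, is [LLS, Theorem 1]. The Zakharov–Kuznetsov limit with magnetic field [LLS], the KdV limit [GuPu] and the KP-II limit [P] have been justified on bounded intervals of the slow time. Singularities can form in one dimension [BCK].

With isothermal pressure, Guo and Pausader [GP] proved small-data global existence in $\mathbb R^3$. A two-dimensional counterpart with pressure was obtained recently; see [EJW, §1.1(4)]. For (1.1) itself, the first global result is due to Ertzbischoff, Jurja and Widmayer [EJW] and to an independent work cited there. The theorem of [EJW] is three-dimensional. It requires smallness in $H^N\cap\dot H^{-1}$ and in a norm with weight $|x|^{1+\beta}$, and it rests on integrable pointwise decay. To my knowledge, global existence for (1.1) in the plane was open even for small Schwartz data.

**Results.** An irrotational solution is described by
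$$
U=\langle D\rangle^{-1}n-i|D|^{-1}\operatorname{div}v .
$$
The linearized equation is $(\partial_t+i\omega(D))U=0$, where $\omega(\xi)=|\xi|/\langle\xi\rangle$.

**Theorem 1.** *Let $d\in\{2,3\}$. There are $N\in\mathbb N$ and $\varepsilon_0>0$ with the following property. If $\operatorname{curl}v_0=0$ and $\|U_0\|_{H^N\cap\dot H^{-1/2}}\le\varepsilon_0$, then (1.1) has a unique global solution $(n,v)\in C([0,\infty);H^{N-1}\times H^N)$. It satisfies*
$$
\sup_{t\ge0}\|U(t)\|_{H^N\cap\dot H^{-1/2}}+\|U\|_{L^4_{t,x}}\lesssim\|U_0\|_{H^N\cap\dot H^{-1/2}},
$$
*and $e^{it\omega}U(t)$ converges in $H^N\cap\dot H^{-1/2}$ as $t\to\infty$.*

No weight, symmetry or neutrality is assumed. For $d=3$ this removes the localization hypothesis of [EJW] from global existence and scattering. We do not optimize $N$.

Now let $d=2$. For real $\Psi\in H^{N+1}(\mathbb R^2)$ and small $h>0$, take the long-wave data
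$$
n_0=h^2(\partial_X\Psi)(hx,h^2y),\qquad v_0=\nabla\big[h\Psi(hx,h^2y)\big]. \tag{1.2}
$$
Write the solution as $(n,v)(t,x,y)=h^2(n^h,v^h)(h^3t,\,h(x-t),\,h^2y)$. By [B], the KP-II equation
$$
2u_\tau+2uu_X+u_{XXX}+\partial_X^{-1}u_{YY}=0,\qquad u(0)=\partial_X\Psi,
$$
has a global solution $u\in C([0,\infty);H^N)$. Put
$$
\omega_h(\xi)=h^{-3}\big(\omega(h\xi_1,h^2\xi_2)-h\xi_1\big),\qquad \omega_0(\xi)=\tfrac12(\xi_2^2/\xi_1-\xi_1^3).
$$
Then $\omega_h=\omega_0+O(h^2)$ on compact subsets of $\{\xi_1>0\}$. Let $S_h(\tau)$ be the unitary Fourier multiplier that preserves real functions and has symbol $e^{-i\tau(\omega_h-\omega_0)}$ for $\xi_1>0$.

**Theorem 2.** *There is $\varepsilon_1>0$ such that, if $\||D_X|^{1/2}\Psi\|_2\le\varepsilon_1$, the solution with data (1.2) is global for all small $h$, and*
$$
\lim_{h\to0}\ \sup_{\tau\ge0}\big\|(n^h,v_1^h,v_2^h)(\tau)-S_h(\tau)(u,u,0)(\tau)\big\|_{L^2}=0 .
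$$
*Without the linear phase correction $S_h$, the convergence holds in $L^2+L^\infty$ uniformly for $\tau\ge0$, and in $L^2$ uniformly on intervals $0\le\tau\le o(h^{-2})$.*

**Method.** Pointwise decay is not available in these spaces, and the $L^2_tL^\infty_x$ Strichartz estimate fails in the plane. At low frequency we adapt the critical KP-II argument of Hadac, Herr and Koch [HHK], which uses the variation spaces of [KT].

At high frequency the equation is quasilinear. We combine normal forms [S] with a strategy of Ifrim and Tataru [IT] (see also [IPT]): prove energy and bilinear $L^2$ bounds without loss of derivatives, and Strichartz bounds with loss. Our bilinear bound comes from a weighted energy, in the spirit of Alinhac's ghost weight [A]. The weight is the value function of a control problem: the largest amount of low-frequency energy that a slowly moving observer can still meet.

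## 2. The equation

Frequencies $\lambda,\mu,\nu$ are dyadic. We write $f_\lambda=P_\lambda f$ for smooth radial Littlewood–Paley projections to $\lambda/2\le|\xi|\le2\lambda$, and $\tilde P_\lambda$ for enlarged ones. Put $f^+=f$ and $f^-=\bar f$. We take $N=4L$ with $L$ large. **Exponents denoted by $C$ do not depend on $L$**; implicit constants may.

Let $G=(1-\Delta)^{-1}$, $E(z)=e^z-1-z$ and $\psi=Gn=\langle D\rangle^{-1}\operatorname{Re}U$. The Poisson equation reads $\phi=\psi-GE(\phi)$. Since $G$ is convolution with a probability measure, iteration expands $\phi$ in a series majorized by the power series $z(s)$ solving $z=s+E(z)$. Thus, for small $\|\psi\|_\infty$,
$$
\mathcal C:=E(\phi)-\tfrac12\psi^2=\sum_{k\ge3}\int\psi(x-y_1)\cdots\psi(x-y_k)\,d\pi_k(y), \tag{2.1}
$$
where the measures $\pi_k$ have total variation at most $C^k$.

For complex $f$ put $n_f=\langle D\rangle\operatorname{Re}f$ and $v_f=\nabla|D|^{-1}\operatorname{Im}f$. The flow preserves irrotationality, and (1.1) becomes
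$$
(\partial_t+i\omega)U=\mathcal N=Q(U,U)+\mathcal R,\qquad \mathcal R=i|D|G\mathcal C,
$$
$$
Q(f,g)=-\langle D\rangle^{-1}\operatorname{div}(v_fn_g)-\tfrac i2|D|(v_f\cdot v_g)+\tfrac i2|D|G(Gn_f\,Gn_g).
$$
Set $Q_s(f,g)=Q(f,g)+Q(g,f)$. The form $Q$ is a finite sum of terms
$$
m_0(D)\big[(m_1(D)f)^\pm(m_2(D)g)^\pm\big],\qquad|\partial^am_0|\lesssim|\xi|^{1-|a|},\quad|\partial^am_{1,2}|\lesssim\langle\xi\rangle|\xi|^{-|a|}. \tag{2.2}
$$
As a function of $\rho=|\xi|$, the dispersion relation satisfies $\omega'=\langle\rho\rangle^{-3}$ and $\omega''=-3\rho\langle\rho\rangle^{-5}$.

**Lemma 1.** *If $\rho_1\le\rho_2\le\rho_3\le\rho_1+\rho_2$, then for all signs*
$$
|\omega(\rho_1)\pm\omega(\rho_2)\pm\omega(\rho_3)|\gtrsim\rho_1\langle\rho_1\rangle^{-2}\rho_3^2\langle\rho_3\rangle^{-2}.
$$

*Proof.* Since $\omega$ increases and $\omega(\rho)/\rho$ decreases, the left side is at least
$$
\omega(\rho_1)+\omega(\rho_2)-\omega(\rho_1+\rho_2)\ge\rho_1\big(\langle\rho_1\rangle^{-1}-\langle\rho_1+\rho_2\rangle^{-1}\big)\ge\frac{\rho_1\rho_2^2}{2\langle\rho_1\rangle^2\langle\rho_1+\rho_2\rangle^2}.\qquad\square
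$$

Choose $c_\lambda\sim\langle\lambda\rangle^{-3}$ so that $\omega'\ge4c_\lambda$ on the support of $\tilde P_\lambda$.

**Lemma 2.** *The kernel $K_\lambda$ of $e^{-it\omega}\tilde P_\lambda^2$ satisfies $|K_\lambda|\lesssim\langle\lambda\rangle^C|t|^{-1}$. If $|x|\le2c_\lambda|t|$, then also $|K_\lambda|\lesssim(c_\lambda|t|)^{-d}$.*

*Proof.* For $|x|\le2c_\lambda|t|$, nonstationary phase gives $|K_\lambda|\lesssim\lambda^d\langle\lambda c_\lambda t\rangle^{-d}$, which implies both bounds. Otherwise use polar coordinates. The angular integral is $\sum_\pm e^{\pm i\rho|x|}a_\pm(\rho|x|)$, where $a_\pm$ are symbols of order at most $-1/2$. Van der Corput's lemma in $\rho$ gives
$$
|K_\lambda|\lesssim\lambda^{d-1}(\lambda|x|)^{-1/2}\big(|t|\lambda\langle\lambda\rangle^{-5}\big)^{-1/2}\lesssim\langle\lambda\rangle^C|t|^{-1}.\qquad\square
$$

## 3. Function spaces and the semilinear estimates

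Functions on $[0,T]$ are extended by zero. The *profile* of $u$ is $f(t)=e^{it\omega}u(t)$. Define
$$
\|u\|_V=\sup_t\|f(t)\|_2+\sup_{t_0<\dots<t_k}\Big(\sum_j\|f(t_j)-f(t_{j-1})\|_2^2\Big)^{1/2},
$$
$$
\|F\|_{V^*}=\sup_{\|w\|_V\le1}\Big|\int_0^T\langle F,w\rangle\,dt\Big|,\qquad\|u\|_{\mathcal U}=\|u(0)\|_2+\|(\partial_t+i\omega)u\|_{V^*}.
$$
In the last norm, $u$ is absolutely continuous on $[0,T]$ and the derivative is taken there. Bounded Fourier multipliers act boundedly in all three norms. Cutoffs to time intervals are bounded on $V$.

**Lemma 3.** *We have $\|u\|_V\lesssim\|u\|_{\mathcal U}$. Moreover, suppose that operators $\mathcal T(t)$ from $L^2$ to a Hilbert space satisfy $\|\mathcal T(t)g\|_{L^2_t}\le A\|g\|_2$ for all $g$. Then*
$$
\|\mathcal T(t)e^{it\omega}u(t)\|_{L^2_t}\lesssim A\|u\|_{\mathcal U}.
$$

*Proof.* For the first claim, test $(\partial_t+i\omega)u$ against $\sum_j1_{[t_{j-1},t_j)}e^{-it\omega}g_j$, whose $V$ norm is $\lesssim(\sum\|g_j\|_2^2)^{1/2}$.

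For the second, let $\|H\|_{L^2_t}\le1$ and put $w(s)=e^{-is\omega}\int_s^T\mathcal T^*H\,dt$. On every interval $I$ we have $\|\int_I\mathcal T^*H\|_2\le A\|H\|_{L^2(I)}$, so $\|w\|_V\lesssim A$. Finally,
$$
\int_0^T\langle\mathcal Te^{it\omega}u,H\rangle\,dt=\langle u(0),w(0)\rangle+\int_0^T\langle(\partial_t+i\omega)u,w\rangle\,dt.\qquad\square
$$

**Lemma 4.** *If $u$ has frequency $\sim\lambda$ and $u'$ has frequency $\sim\mu\lesssim\lambda$, then*
$$
\|u\|_{L^4_{t,x}}\lesssim\langle\lambda\rangle^C\|u\|_V,\qquad\|uu'\|_{L^2_{t,x}}\lesssim\langle\lambda\rangle^C(\mu/\lambda)^{1/4}\|u\|_V\|u'\|_V .
$$

*Proof.* First consider free waves. The $L^4$ bound follows from Lemma 2 by $TT^*$ and the Hardy–Littlewood–Sobolev inequality. It gives the bilinear bound when $\mu\sim\lambda$.

Let $\mu\ll\lambda$. For $|\xi|\sim\lambda$, $\rho\lesssim\mu$ and $|\theta|=1$, we have $\angle(\theta,\xi-\rho\theta)\ge\angle(\theta,\xi)$. Hence
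$$
\partial_\rho\big[\omega(\rho)+\omega(\xi-\rho\theta)\big]=\omega'(\rho)-\omega'(|\xi-\rho\theta|)\cos\angle(\theta,\xi-\rho\theta)\gtrsim\langle\lambda\rangle^{-5}\big(\lambda^2+\angle(\theta,\xi)^2\big).
$$
Integrating in $\rho$ and then in $\theta$ gives
$$
\sup_{s,\,|\xi|\sim\lambda}\int_{|\eta|\sim\mu}\delta_0\big(s-\omega(\eta)-\omega(\xi-\eta)\big)\,d\eta\lesssim\langle\lambda\rangle^C\mu/\lambda .
$$
Plancherel and Cauchy–Schwarz give the bilinear bound for free waves, with the factor $(\mu/\lambda)^{1/2}$.

Now let $\|u\|_V=\|u'\|_V=1$. Approximate the profile by step functions, starting a new step whenever it has moved by $2^{-k}$, and take successive differences, as in [KT, HHK]. This writes $u=\sum_{k\ge0}u^{(k)}$ almost everywhere, where the profile of $u^{(k)}$ has $O(4^k)$ steps of norm $O(2^{-k})$. Do the same for $u'$. Summing over steps gives
$$
\|u^{(k)}\|_{L^4}\lesssim\langle\lambda\rangle^C2^{-k/2},\qquad \|u^{(k)}u'^{(l)}\|_{L^2}\lesssim\langle\lambda\rangle^C\min\big((\mu/\lambda)^{1/2},2^{-(k+l)/2}\big).
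$$
Sum over $k$ and $l$. $\square$

**Modulation.** Fix a Schwartz function $\chi$ whose Fourier transform is supported in $[-1,1]$ and equals $1$ near $0$. For $M>0$ set
$$
u^<(t)=\int M\chi(Ms)e^{-is\omega}u(t-s)\,ds,\qquad u^>=u-u^< .
$$
The profile of $u^<$ has time frequencies in $[-M,M]$. Splitting the time axis into arithmetic progressions gives $\|f(\cdot-s)-f\|_{L^2_{t,x}}\le|s|^{1/2}\|u\|_V$. Therefore
$$
\|u^<\|_V\lesssim\|u\|_V,\qquad\|u^>\|_{L^2_{t,x}}\lesssim M^{-1/2}\|u\|_V. \tag{3.1}
$$
Let $\chi_1(s)=1_{s>0}-\int_{-\infty}^s\chi$, which is bounded and rapidly decreasing. With $F=1_{[0,T]}(\partial_t+i\omega)u$, integration by parts gives
$$
u^>(t)=\int\chi_1(Ms)e^{-is\omega}F(t-s)\,ds+\chi_1(Mt)e^{-it\omega}u(0)-\chi_1(M(t-T))e^{-i(t-T)\omega}u(T). \tag{3.2}
$$

Write $I(u_1,u_2,u_3)=\iint u_1^\pm u_2^\pm u_3^\pm\,dx\,dt$, with any fixed signs. Suppose that $u_1$ has frequency $\sim\mu\lesssim\lambda$ and that $u_2,u_3$ have frequency $\sim\lambda$. Take $M=c\,\mu\langle\mu\rangle^{-2}\lambda^2\langle\lambda\rangle^{-2}$ with $c$ small. Lemma 1 gives $I(u_1^<,u_2^<,u_3^<)=0$, so
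$$
I(u_1,u_2,u_3)=I(u_1^>,u_2,u_3)+I(u_1^<,u_2,u_3^>)+I(u_1^<,u_2^>,u_3^<). \tag{3.3}
$$
The first term is $\lesssim M^{-1/2}\|u_1\|_V\|\tilde P_\mu(u_2^\pm u_3^\pm)\|_{L^2}$, and the last factor is square summable in $\mu$ by the $L^4$ bound. The other two terms are $\lesssim M^{-1/2}\langle\lambda\rangle^C(\mu/\lambda)^{1/4}\prod\|u_j\|_V$. Thus, for any family $u_{1,\mu}$ with frequencies $\sim\mu$,
$$
\sum_{\mu\lesssim\lambda}|I(u_{1,\mu},u_2,u_3)|\lesssim\lambda^{-1}\langle\lambda\rangle^C\Big(\sum_\mu\mu^{-1}\|u_{1,\mu}\|_V^2\Big)^{1/2}\|u_2\|_V\|u_3\|_V. \tag{3.4}
$$

Put
$$
\|f\|_{(k)}^2=\sum_\lambda\lambda^{-1}\langle\lambda\rangle^{2k}\|f_\lambda\|_V^2,\qquad\|F\|_*^2=\sum_\lambda\lambda^{-1}\|F_\lambda\|_{V^*}^2 .
$$
Let $\lambda_0\ge32$ be a dyadic constant, fixed in Section 4. Apply (3.4) to (2.2), with the test function first in the third slot and then in the first. We obtain
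$$
\|Q_s(P_{\le\lambda/\lambda_0}f,g_\lambda)\|_{V^*}\lesssim\langle\lambda\rangle^C\|f\|_{(0)}\|g_\lambda\|_V, \tag{3.5}
$$
$$
\|Q(f_\lambda,g_\nu)\|_*\lesssim\lambda^{-1}\langle\lambda\rangle^C\|f_\lambda\|_V\|g_\nu\|_V\qquad(\nu\sim\lambda). \tag{3.6}
$$
The output in (3.5) has frequency $\sim\lambda$. Summing gives
$$
\|Q(f,g)\|_*\lesssim\|f\|_{(C)}\|g\|_{(C)}. \tag{3.7}
$$
These bounds lose derivatives at high frequency. The next four sections remove that loss.

## 4. Weighted energies

Let $K_0$ be a large absolute constant, fixed in Section 6. For $\lambda\ge1$, call a Lipschitz function $b$ on $\mathbb R\times\mathbb R^d$ *$\lambda$-admissible* if, with $\beta=-\partial_tb$, almost everywhere
$$
0\le b\le1,\qquad|\nabla b|^2\le\beta\le1,\qquad K_0\lambda^{-3}|\nabla b|\le\beta .
$$
This class is translation invariant and contains $b=1$. Define
$$
X_\lambda^2=\sup_{0\le t\le T}\|U_\lambda(t)\|_2^2+\sup_{b\ \lambda\text{-admissible}}\int_0^T\!\!\int\beta|U_\lambda|^2\,dx\,dt .
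$$
Let $\Theta_R(x)=R^{-d}\langle x/R\rangle^{-d-1}$.

**Lemma 5.** *Let $c_\nu\ge K_0\lambda^{-3}$ and $R\ge1$. Let $u$ have frequency $\sim\nu$, and let $\tilde u$ be any space-time translate of $u$. Then*
$$
\big\|(\Theta_R*|\tilde u|^2)^{1/2}U_\lambda\big\|_{L^2_{t,x}}\lesssim R^{-1/2}\langle\nu\rangle^C\|u\|_{\mathcal U}X_\lambda, \tag{4.1}
$$
$$
\|\tilde u\,U_\lambda\|_{L^2_{t,x}}\lesssim\nu^{1/2}\langle\nu\rangle^C\|u\|_{\mathcal U}X_\lambda. \tag{4.2}
$$

*Proof.* For $R=\langle1/\nu\rangle$ we have $|\tilde u|^2\lesssim\langle\nu\rangle^d\,\Theta_R*|\tilde u|^2$, so (4.1) implies (4.2). Translates of free waves are free waves. By Lemma 3 it therefore suffices to prove (4.1) for $\tilde u=e^{-it\omega}\tilde P_\nu u_0$ with $\|u_0\|_2=1$.

Write $c=c_\nu$, and call a curve $\gamma$ *slow* if it is $c$-Lipschitz. Let $B_t$ be the ball of radius $r$ about $\gamma(t)$. The operator $1_{B_t}e^{-i(t-t')\omega}\tilde P_\nu^2\,1_{B_{t'}}$ is uniformly bounded on $L^2$. If $c|t-t'|\ge2r$, Lemma 2 bounds its norm by $O\big((r/(c|t-t'|))^d\big)$. By $TT^*$ and Schur's test,
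$$
\int\!\!\int_{B_t}|\tilde u|^2\,dx\,dt\lesssim r/c.
$$
Put $g=\Theta_R*|\tilde u|^2$ and $S=(Rc)^{-1}$. Summing over $r=2^kR$ gives
$$
\int g(t,\gamma(t))\,dt\lesssim S\quad\text{for every slow curve }\gamma.
$$
Also $|\nabla g|\lesssim g\lesssim S$. Define
$$
b_0(t,x)=\sup\Big\{\int_t^\infty g(t',\gamma(t'))\,dt':\ \gamma\text{ slow},\ \gamma(t)=x\Big\}.
$$
Then $0\le b_0\lesssim S$, and translating the curves shows that $|\nabla b_0|\lesssim S$. For $s>0$,
$$
b_0(t,x)=\sup_\gamma\Big\{\int_t^{t+s}g(t',\gamma(t'))\,dt'+b_0\big(t+s,\gamma(t+s)\big)\Big\}.
$$
Hence $|\partial_tb_0|\lesssim S$. Taking straight lines in this identity gives
$$
-\partial_tb_0\ge g+c|\nabla b_0|
$$
at every point of differentiability.

Let $b$ be a small constant multiple of $cS^{-1}b_0$. Then $0\le b\le 1$, $\beta\le1$, $|\nabla b|\le c$ and $\beta\ge c|\nabla b|$. So $b$ is $\lambda$-admissible. Since $g\lesssim Sc^{-1}\beta$, we get $\iint g|U_\lambda|^2\lesssim R^{-1}c^{-2}X_\lambda^2$. $\square$

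Fix $\lambda_0$ so large that $c_\nu\ge K_0\lambda^{-3}$ whenever $\lambda\ge\lambda_0\max(1,\nu)$.

## 5. The bootstrap

For a solution on $[0,T]$ define
$$
\mathcal A^2=\sum_\lambda\lambda^{-1}\|U_\lambda\|_{\mathcal U}^2,\qquad
\delta^2=\sum_\lambda\lambda\langle\lambda\rangle^{6L}\|U_\lambda\|_{\mathcal U}^2+\sum_{\lambda\ge1}\lambda^{2N}X_\lambda^2,\qquad\varepsilon=\mathcal A+\delta .
$$

**Proposition 6.** *If $L$ is large and $\varepsilon$ is small, then, uniformly in $T$,*
$$
\mathcal A\lesssim\|U_0\|_{\dot H^{-1/2}}+\varepsilon^2,\qquad\delta^2\lesssim\|U_0\|^2_{\dot H^{1/2}\cap\dot H^N}+\varepsilon\delta^2 .
$$

The proof occupies this section and the next two. By definition there is a sequence with $\|a\|_{\ell^2}\lesssim1$ such that
$$
\|U_\lambda\|_{\mathcal U}\lesssim a_\lambda\langle\lambda\rangle^{-3L}\min(\varepsilon\lambda^{1/2},\delta\lambda^{-1/2}). \tag{5.1}
$$
In particular $\|\psi\|_{L^\infty}\lesssim\varepsilon$ and $\|\psi\|_{L^4}\lesssim(\varepsilon\delta)^{1/2}$.

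For every dyadic $\lambda$ set
$$
Y_\lambda=\lambda^{-N}\Big(\delta\lambda^{-1}+\sum_{\nu\ge1}\min(\lambda/\nu,\nu/\lambda)\,\nu^NX_\nu\Big).
$$
Then $\sup_t\|U_\lambda\|_2\lesssim Y_\lambda$, and $X_\lambda\le Y_\lambda$ for $\lambda\ge1$. Also
$$
\sum_{\nu\gtrsim\lambda}Y_\nu\lesssim Y_\lambda,\qquad\sum_{\lambda\ge1}\lambda^{2N}Y_\lambda^2\lesssim\delta^2 .
$$

Write $\mathsf B(f,g)=\sup_y\|f(t,x-y)g(t,x)\|_{L^2_{t,x}}$. Spatial convolution with a finite measure acts boundedly in either argument. For all $\mu,\lambda$,
$$
\mathsf B(U_\mu,U_\lambda)\lesssim\varepsilon\mu^{1/2}\langle\mu\rangle^{-L}Y_\lambda. \tag{5.2}
$$
Indeed, for $\lambda\ge\lambda_0\max(1,\mu)$ this follows from (4.2). Otherwise $\lambda\lesssim\langle\mu\rangle$, and the $L^4$ bound gives $\varepsilon\mu^{1/2}\langle\mu\rangle^{C-3L}\delta\lambda^{-1/2}\langle\lambda\rangle^{C-3L}$, which suffices.

### Decomposition of the quadratic term

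For a symbol $m(\eta,\xi)$ with inverse Fourier transform $K$, let
$$
T_m(f,g)(x)=\iint K(y,z)f(x-y)g(x-z)\,dy\,dz .
$$
Fix $\lambda\ge1/32$ and split $P_\lambda Q(U,U)$ into two kinds of terms.

*Balanced terms* have both input frequencies larger than $\lambda/32$. They have the form $T_m(U_\mu^\pm,U_\nu^\pm)$ with $\mu\ge\nu>\lambda/32$. All three frequencies are $\gtrsim1$ and $\lesssim\mu$, so $m$ and its derivatives are bounded by powers of $\langle\mu\rangle$.

*High–low terms* are $P_\lambda Q_s(U_\mu,U)$ with $\mu\le\lambda/32$. Let $\mathcal S$ be the class of symbols supported in $\mu/4\le|\eta|\le4\mu$, $\lambda/3\le|\xi|\le3\lambda$, with
$$
|\partial_\eta^a\partial_\xi^{a'}m|\lesssim\langle\mu\rangle^2\mu^{-|a|}\lambda^{-|a'|}.
$$
In each term of $Q_s$, the outer multiplier and the multiplier on the high-frequency input have total order at most one. Commuting $P_\lambda$ and the outer multiplier past the low-frequency factor therefore produces symbols of size $O(\mu\langle\mu\rangle)$, with corresponding derivative bounds. What remains is
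$$
-v_\mu\cdot\nabla U_\lambda+n_\mu\,\omega\operatorname{Im}U_\lambda+i\psi_\mu\,\omega G\operatorname{Re}U_\lambda .
$$
Separating $U$ from $\bar U$, we obtain, with $m_\pm,m'_\pm\in\mathcal S$,
$$
\begin{aligned}
P_\lambda Q_s(U_\mu,U)={}&i\big(-v_\mu\cdot D-\tfrac12n_\mu\omega+\tfrac12\psi_\mu\omega G\big)U_\lambda\\
&+\sum_\pm\Big(\mu\,T_{m_\pm}(U_\mu^\pm,U)+T_{m'_\pm}(U_\mu^\pm,\bar U)\Big).
\end{aligned} \tag{5.3}
$$

**Lemma 7.** *Put $F_\lambda=P_\lambda\mathcal N+v\cdot\nabla U_\lambda$. For $\lambda\ge1/32$,*
$$
\|F_\lambda\|_{L^2_{t,x}}\lesssim\varepsilon Y_\lambda,\qquad\|(P_\lambda\mathcal R)\,U_\lambda\|_{L^1_{t,x}}\lesssim\varepsilon^2Y_\lambda^2. \tag{5.4}
$$
*For all frequencies and all $y,z$,*
$$
\|(P_\mu\mathcal N)(\cdot-y)\,U_\nu(\cdot-z)\,U_\lambda\|_{L^1_{t,x}}\lesssim\varepsilon^2\mu\langle\mu\rangle^{C-L}Y_\nu Y_\lambda, \tag{5.5}
$$
$$
\|\mathcal C\|_{L^{4/3}_{t,x}}\lesssim\varepsilon^2\delta,\qquad\|P_\lambda\mathcal R\|_{V^*}\lesssim\varepsilon^2\delta\,\lambda\langle\lambda\rangle^{C-N}. \tag{5.6}
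$$

*Proof.* Consider first the quadratic terms. In $F_\lambda$, the transport terms in (5.3) cancel the part of $v\cdot\nabla U_\lambda$ with $\mu\le\lambda/32$. Every remaining term is $T_m(U_\mu^\pm,U_\nu^\pm)$ with $\nu\gtrsim\lambda$ and $\|K\|_1\lesssim\langle\mu\rangle^C$. Apply (5.2) and sum.

In (5.5), the kernel of $m_0(D)P_\mu$ has $L^1$ norm $O(\mu)$, and one of the two inputs has frequency $\gtrsim\mu$. Pair one input with $U_\nu$ and the other with $U_\lambda$, and use (5.2).

Now consider $\mathcal R$. Let $\kappa=\lambda/(8k)$. A product of $k$ translates of $P_{\le\kappa}\psi$ is annihilated by $P_\lambda$. By telescoping, the $k$-th product in (2.1) can therefore be replaced, under $P_\lambda$, by $k$ products that each contain a factor $P_{>\kappa}\psi$. By (5.2),
$$
\mathsf B(\psi,P_{>\kappa}\psi)\lesssim\varepsilon\delta\kappa^{-N-1},\qquad\mathsf B(\psi,U_\nu)\lesssim\varepsilon Y_\nu,\qquad\mathsf B(P_{>\kappa}\psi,U_\nu)\lesssim\varepsilon\langle\kappa\rangle^{1-L}Y_\nu .
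$$
Place all unpaired factors in $L^\infty$. The first two bounds give (5.4). The last two, with $\kappa=\mu/(8k)$, give (5.5). The sums over $k$ converge because powers of $k$ are absorbed by $(C\varepsilon)^k$.

Three factors in $L^4$ give the first part of (5.6). The first bound above, with a third factor in $L^4$, improves it to $\|P_\lambda\mathcal C\|_{L^{4/3}}\lesssim\varepsilon^2\delta\langle\lambda\rangle^{-N}$. Duality with Lemma 4 finishes the proof. $\square$

## 6. The energy estimate

We prove that, for $\lambda\ge1$,
$$
X_\lambda^2\lesssim\|U_\lambda(0)\|_2^2+\varepsilon Y_\lambda^2. \tag{6.1}
$$
Let $b$ be $\lambda$-admissible. Time integrals in this section are over any $[0,t]\subset[0,T]$.

If $p(D)$ has kernel $k$, then
$$
|\langle[p(D),b]f,U_\lambda\rangle|\le\int_0^1\!\!\iint|z||k(z)|\,|\nabla b(x-\theta z)|\,|f(x-z)|\,|U_\lambda(x)|\,dx\,dz\,d\theta .
$$
Use Cauchy–Schwarz and the translation invariance of the admissible class. The two conditions on $\nabla b$ give, respectively,
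$$
\int|\langle[p,b]f,U_\lambda\rangle|\,dt\le\|zk\|_1\|f\|_{L^2_{t,x}}X_\lambda, \tag{6.2}
$$
$$
\int|\langle[p,b]U_\lambda,U_\lambda\rangle|\,dt\le\|zk\|_1K_0^{-1}\lambda^3X_\lambda^2. \tag{6.3}
$$
When both functions have frequency $\sim\lambda$, we may replace $\omega$ in such a commutator by $(\omega-1)\tilde P_\lambda$. For this multiplier $\|zk\|_1\lesssim\lambda^{-3}$.

**Lemma 8.** *Let $\nu\ge\lambda/32$, $f=U_\mu^{\iota_1}$ and $g=U_\nu^{\iota_2}$, where $\iota_1,\iota_2$ are signs. Put*
$$
\Phi=\iota_1\omega(\eta)+\iota_2\omega(\xi)-\omega(\xi+\eta).
$$
*Suppose that $m$ is supported where $|\xi+\eta|\sim\lambda$, and that the kernel $K$ of $m/\Phi$ satisfies $\iint|K|\langle\nu z\rangle\lesssim\langle\mu\rangle^C$. Then*
$$
\Big|\int\langle b\,T_m(f,g),U_\lambda\rangle\,dt\Big|\lesssim\varepsilon\mu^{1/2}\langle\mu\rangle^{C-L}Y_\nu Y_\lambda .
$$

*Proof.* Let $H=T_{m/\Phi}(f,g)$, $f'=(P_\mu\mathcal N)^{\iota_1}$ and $g'=(P_\nu\mathcal N)^{\iota_2}$. Then
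$$
\begin{aligned}
\frac d{dt}\langle bH,U_\lambda\rangle={}&-i\langle b\,T_m(f,g),U_\lambda\rangle-\langle\beta H,U_\lambda\rangle+i\langle[\omega,b]H,U_\lambda\rangle\\
&+\langle b\,T_{m/\Phi}(f',g),U_\lambda\rangle+\langle b\,T_{m/\Phi}(f,g'),U_\lambda\rangle+\langle bH,P_\lambda\mathcal N\rangle .
\end{aligned}
$$
Integrate in time. The boundary terms are $\lesssim\langle\mu\rangle^C\|f\|_{L^\infty}Y_\nu Y_\lambda$, which is acceptable by (5.1) and Bernstein's inequality. The terms containing $\beta$ and $[\omega,b]$ are $\lesssim\|H\|_{L^2_{t,x}}X_\lambda$, by $\beta\le\beta^{1/2}$ and (6.2). They are acceptable by (5.2). The term containing $f'$ is bounded by (5.5).

In the last two terms, substitute $g'=-v\cdot\nabla g+F_\nu^{\iota_2}$ and $P_\lambda\mathcal N=-v\cdot\nabla U_\lambda+F_\lambda$. The terms containing $F$ contribute at most
$$
\langle\mu\rangle^C\big(\|F_\nu\|_{L^2}\,\mathsf B(f,U_\lambda)+\|F_\lambda\|_{L^2}\,\mathsf B(f,g)\big),
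$$
which is acceptable by (5.2) and (5.4).

Up to sign, the two transport terms add up to the integral of $K(y,z)\,b(x)f(x-y)$ against
$$
\big(v(x-z)-v(x)\big)\cdot\nabla g(x-z)\,\bar U_\lambda(x)+v(x)\cdot\nabla_x\big(g(x-z)\bar U_\lambda(x)\big).
$$
For fixed $y,z$, the first part contributes at most
$$
|z|\,\mathsf B(\nabla v,\nabla g)\,\mathsf B(f,U_\lambda)\lesssim\nu|z|\,\varepsilon Y_\nu\,\mathsf B(f,U_\lambda).
$$
In the second part integrate by parts in $x$. Since $|b|,|\nabla b|\le1$, it contributes at most
$$
\langle\mu\rangle\big(\mathsf B(v,g)+\mathsf B(\nabla v,g)\big)\mathsf B(f,U_\lambda).
$$
Integrate against $|K|$ and apply (5.2). $\square$

*Proof of (6.1).* We have
$$
\frac d{dt}\langle bU_\lambda,U_\lambda\rangle+\langle\beta U_\lambda,U_\lambda\rangle=i\langle[\omega,b]U_\lambda,U_\lambda\rangle+2\operatorname{Re}\langle bP_\lambda\mathcal N,U_\lambda\rangle .
$$
By (6.3), the commutator contributes at most $CK_0^{-1}X_\lambda^2$, with $C$ absolute. The remainder $\mathcal R$ is bounded by (5.4). Lemma 8 applies to the balanced terms, because $|\Phi|\gtrsim\langle\mu\rangle^{-1}$ on their supports by Lemma 1.

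It remains to treat (5.3). Its first line is a sum of terms $iAp(D)U_\lambda$. Here $A$ is real and of frequency $\mu$, and $p$ is a real symbol of order at most one, which we cut off to $|\xi|\sim\lambda$. For such a term,
$$
2\operatorname{Re}\langle ibA\,pU_\lambda,U_\lambda\rangle=i\langle b[A,p]U_\lambda,U_\lambda\rangle+i\langle[b,p](AU_\lambda),U_\lambda\rangle .
$$
The last term is bounded by (6.2) and (5.2). The commutator $[A,p]U_\lambda$ is a sum of terms $\mu T_m(U_\mu^\pm,U_\lambda)$ with $m\in\mathcal S$. So only two types of terms remain, both with $\nu\sim\lambda$.

* If $\iota_2=+$, the symbol lies in $\mu\mathcal S$. Here $|\Phi|\gtrsim\mu\langle\mu\rangle^{-2}$ by Lemma 1, and $|\partial_\eta^a\partial_\xi^{a'}\Phi|\lesssim\mu^{1-|a|}\lambda^{-|a'|}$.
* If $\iota_2=-$, the symbol lies in $\mathcal S$. Here $|\Phi|\ge\omega(\xi+\eta)\gtrsim1$, and $|\partial_\eta^a\partial_\xi^{a'}\Phi|\lesssim\mu^{-|a|}\lambda^{-|a'|}$.

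In both cases the kernel hypothesis of Lemma 8 holds. After summation over $\mu$ and $\nu\gtrsim\lambda$, the nonlinear terms contribute $O(\varepsilon Y_\lambda^2)$.

Take $b=1$ to bound the first part of $X_\lambda^2$, and the supremum over $b$ to bound the second. Choose $K_0$ large enough to absorb the linear commutator. This proves (6.1). $\square$

## 7. The dispersive estimate and the proof of Theorem 1

The only interaction for which the loss in Section 3 matters is the following one.

**Lemma 9.** *For $\lambda\ge\lambda_0$,*
$$
\|Q_s(P_{\le\lambda/\lambda_0}U,U_\lambda)\|_{V^*}\lesssim\varepsilon\delta\lambda^{C-3L-L/4}.
$$

*Proof.* Let $\|w\|_V\le1$, with $w$ supported in $[0,T]$. We must sum $I(u_1,u_2,u_3)$ over $\mu\le\lambda/\lambda_0$, where
$$
u_1=m_1(D)U_\mu,\qquad u_2=m_2(D)U_\lambda,\qquad u_3=\bar m_0(D)\tilde P_\lambda w.
$$
Use (3.3), with $M\sim\mu\langle\mu\rangle^{-2}$. We absorb powers of $\langle\mu\rangle$ into $\lambda^C$ and recall that $X_\lambda\le\delta\lambda^{-N}$.

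*The term $I(u_1^<,u_2,u_3^>)$.* The function $u_1^<$ is an average of time translates of $e^{-is\omega}u_1$. So (4.2) and (5.1) give $\|u_1^<u_2\|_{L^2}\lesssim\varepsilon\delta\mu\lambda^{C-N}$. By (3.1), the term is $\lesssim\varepsilon\delta\mu^{1/2}\lambda^{C-N}$.

*The term $I(u_1^<,u_2^>,u_3^<)$.* By (5.2) and (5.4), $\|P_\lambda\mathcal N\|_{L^2}\lesssim\lambda Y_\lambda$. Hence (3.1) and (3.2) give
$$
\|u_2^>\|_{L^2}\lesssim\delta\lambda^C\min(\mu^{-1/2}\lambda^{-3L},\mu^{-1}\lambda^{-4L})\le\delta\mu^{-5/8}\lambda^{C-3L-L/4}.
$$
Lemma 4 gives $\|u_1^<u_3^<\|_{L^2}\lesssim\varepsilon\mu^{3/4}\lambda^C$. The product has a factor $\mu^{1/8}$, so its sum over $\mu$ is acceptable.

*The term $I(u_1^>,u_2,u_3)$.* Insert (3.2) for $u_1^>$. In each endpoint term, pair the free wave with $u_2$ by (4.2), and put the product of $\chi_1$ and $u_3$ in $L^2_{t,x}$. This gives $\varepsilon\delta\mu^{1/2}\lambda^{C-N}$.

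In the integral term, write $U^{lo}=P_{\le\lambda/\lambda_0}U$, $U^{hi}=U-U^{lo}$ and
$$
\mathcal N=Q(U^{hi},U^{hi})+\big[Q(U^{lo},U)+Q(U^{hi},U^{lo})\big]+\mathcal R .
$$
Each part is a sum of terms $m_0'(D)J$, with $m_0'$ as in (2.2). Let $R=\langle1/\mu\rangle$. The kernel of $e^{-is\omega}m_1m_0'P_\mu$ is $O(\lambda^C\mu\langle s\mu\rangle^{d+1}\Theta_R)$, and
$$
\int|\chi_1(Ms)|\,\mu\langle s\mu\rangle^{d+1}ds\lesssim\lambda^C .
$$

For the first part, the contribution to $u_1^>$ has $L^2_{t,x}$ norm $\lesssim\lambda^C\|P_\mu J\|_{L^2}$. The functions $J,u_2,u_3$ do not depend on $\mu$. By orthogonality and the $L^4$ bound, the sum over $\mu$ is
$$
\lesssim\lambda^C\|J\|_{L^2}\|u_2u_3\|_{L^2}\lesssim\delta^3\lambda^{C-9L}.
$$

For the second part, $J=AA'$, where $A$ is a multiplier applied to $(U^{lo})^\pm$ and $\|A'\|_{L^4}\lesssim\varepsilon$. Use Cauchy–Schwarz, and apply (4.1) to each dyadic piece of $A$. The contribution is
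$$
\lesssim\lambda^C\sup_s\big\|(\Theta_R*|A(t-s)|^2)^{1/2}u_2\big\|_{L^2}\|A'\|_{L^4}\|u_3\|_{L^4}\lesssim\varepsilon^2\delta R^{-1/2}\lambda^{C-N}.
$$

For the third part, $J=\mathcal C$. By Young's inequality and (5.6), the contribution to $u_1^>$ has $L^{4/3}_tL^4_x$ norm $\lesssim\lambda^CR^{-d/2}\varepsilon^3$. Put $u_2$ in $L^\infty_tL^2_x$ and $u_3$ in $L^4_{t,x}$. This gives $\varepsilon^3\delta R^{-d/2}\lambda^{C-N}$.

Since $R^{-1}\le\min(1,\mu)$, the last two bounds can also be summed over $\mu$. $\square$

*Proof of Proposition 6.* The bound on $\mathcal A$ follows from (3.7) and (5.6). The sum in $\delta^2$ containing $X_\lambda$ is bounded by (6.1). It remains to show that
$$
\Big(\sum_\lambda\lambda\langle\lambda\rangle^{6L}\|P_\lambda\mathcal N\|_{V^*}^2\Big)^{1/2}\lesssim\varepsilon\delta .
$$
For $\mathcal R$ use (5.6). For the terms $Q_s(P_{\le\lambda/\lambda_0}U,U_\lambda)$, use (3.5) if $\lambda<\lambda_0$ and Lemma 9 otherwise. The remaining terms are $Q(U_\lambda,U_\nu)$ with $\nu\sim\lambda$, and their output frequency is $\lesssim\lambda$. By (3.6) and (5.1) they contribute
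$$
\lesssim\sum_{\nu\sim\lambda}\langle\lambda\rangle^{3L+C}\|U_\lambda\|_V\|U_\nu\|_V\lesssim\varepsilon\delta\sum_{\nu\sim\lambda}a_\lambda a_\nu\lesssim\varepsilon\delta.\qquad\square
$$

*Proof of Theorem 1.* By [LLS, Theorem 1] there is a unique local solution with $U\in C([0,T];H^N)$. It can be continued as long as $\|U\|_{H^N}$ stays small.

We check that $\varepsilon=\varepsilon(T)$ is finite and continuous. At fixed time, the decomposition of Section 5, Hölder's inequality and the algebra property of $H^N$ give
$$
\|P_\lambda\mathcal N\|_2\lesssim\lambda\langle\lambda\rangle^{-N}\|U\|_{H^N}^2,\qquad\sum_{\lambda\ge1}\lambda^{2N}\|F_\lambda\|_2^2\lesssim\|U\|_{H^N}^4 .
$$
The first bound shows that the weighted $\ell^2$ sums of $\mathcal U$ norms are Lipschitz in $T$. The second, together with the $L^2$ estimate for $(\partial_t+i\omega+v\cdot\nabla)U_\lambda=F_\lambda$, shows that $\sum_{\lambda\ge1}\lambda^{2N}\sup_{[0,T]}\|U_\lambda\|_2^2<\infty$. Each $X_\lambda$ is continuous in $T$, and $X_\lambda^2\le(1+T)\sup_{[0,T]}\|U_\lambda\|_2^2$. Dominated convergence proves the claim.

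Since $\varepsilon(0)\lesssim\varepsilon_0$, Proposition 6 and a continuity argument give, for all $T$,
$$
\varepsilon\lesssim\|U_0\|_{H^N\cap\dot H^{-1/2}},\qquad\delta\lesssim\|U_0\|_{\dot H^{1/2}\cap\dot H^N}. \tag{7.1}
$$
So the solution is global. The $L^4$ bound follows from Lemma 4 and (5.1).

Each profile $e^{it\omega}U_\lambda$ has finite 2-variation on $[0,\infty)$, and therefore converges in $L^2$. By (7.1), $\sum_\lambda(\lambda^{-1}+\lambda^{2N})\sup_t\|U_\lambda\|_2^2<\infty$. Dominated convergence gives scattering in $H^N\cap\dot H^{-1/2}$. $\square$

## 8. Proof of Theorem 2

**Lemma 10.** *Let $U$ be as in Theorem 1, with $\varepsilon_0$ small enough. Let $W:[0,T]\to L^2$ be continuous and piecewise $C^1$, with Fourier support in a compact subset of $\{0<|\xi|\le1\}$. If*
$$
\sigma=\|W(0)-U_0\|_{\dot H^{-1/2}}+\|(\partial_t+i\omega)W-Q(W,W)\|_*+\delta
$$
*is small enough, then $\sup_{[0,T]}\|U-W\|_{\dot H^{-1/2}}\lesssim\sigma$, uniformly in $T$.*

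*Proof.* Let $e^2=\sum_\lambda\lambda^{-1}\|(U-W)_\lambda\|_{\mathcal U}^2$. Since $W$ has no high frequencies, $\|U-W\|_{(C)}\lesssim e+\delta$. By (3.7) and (5.6),
$$
e\lesssim\sigma+(\varepsilon+e)(e+\delta).
$$
Continuity in $T$ gives $e\lesssim\sigma$. $\square$

**Scaling.** Put
$$
(\Sigma_hg)(x,y)=h^2g(hx,h^2y),\qquad|\xi|_h=(\xi_1^2+h^2\xi_2^2)^{1/2},\qquad\|g\|_{\pm,h}=\||D|_h^{\pm1/2}g\|_2 .
$$
We allow $h=0$ in the last two definitions. Then
$$
\|\Sigma_hg\|_{\dot H^{-1/2}}=\|g\|_{-,h}\le\|g\|_{-,0},\qquad\|\Sigma_hg\|_2=h^{1/2}\|g\|_2,\qquad\|\Sigma_hg\|_{\dot H^{1/2}}=h\|g\|_{+,h}.
$$
Let $\Pi_\pm$ be the Fourier projections to $\pm\xi_1>0$. With $\tau=h^3t$, define the profiles
$$
f^h(\tau)=\Sigma_h^{-1}e^{it\omega}U(t),\qquad f(\tau)=2e^{i\tau\omega_0}\Pi_+u(\tau).
$$
By Duhamel's formula, $f$ is continuous in $\|\cdot\|_{-,0}$.

The data (1.2) give $f^h(0)=\langle h|D|_h\rangle^{-1}\partial_X\Psi+i|D|_h\Psi$. Hence
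$$
\|f^h(0)-f(0)\|_{-,h}\to0,\qquad\|U_0\|_{H^N\cap\dot H^{-1/2}}\le2\varepsilon_1+o(1),\qquad\|U_0\|_{\dot H^{1/2}\cap\dot H^N}=O(h).
$$
Take $\varepsilon_1=\varepsilon_0/4$. Theorem 1 applies for small $h$, and (7.1) gives $\delta=O(h)$.

We shall use one consequence of (3.1). Suppose that the profile of $F\in L^2(\mathbb R\times\mathbb R^2)$ has no time frequencies in $[-M,M]$. Then, for every interval $J\subset[t_1,\infty)$ with $t_1\ge0$,
$$
\|1_JF\|_{V^*}\lesssim M^{-1/2}\big(\|F\|_{L^2(t\ge t_1/2)}+\langle Mt_1\rangle^{-1}\|F\|_{L^2}\big). \tag{8.1}
$$
Indeed, $\int\langle F,w\rangle=\int\langle F,w^>\rangle$. If $w$ is supported in $J$, then $\|w^>(t)\|_2\lesssim\langle M(t-t_1)\rangle^{-2}\|w\|_V$ for $t<t_1$.

**Step 1: bounded slow times.** Fix $\tau_1$ and a small $\sigma>0$. Let $\Pi$ be the Fourier projection to $\{\Lambda^{-1}\le|\xi_1|\le\Lambda,\ |\xi_2|\le\Lambda\}$. For a function $z(\tau)$ write
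$$
z^\sharp(t,x,y)=\big(\Sigma_hz(h^3t)\big)(x-t,y).
$$
Put $q=\Pi u$ and $W=(2\Pi_+q)^\sharp$ for $0\le\tau\le\tau_1$.

For fixed $\Lambda$, the rescaled functions $n_W$, $Gn_W$ and $v_W$ equal $q$, $q$ and $(q,0)$, up to errors $O(h)$ in $L^2\cap L^\infty$. The last two terms of $Q$ cancel to leading order, so
$$
Q(W,W)=h^3\big(-\partial_X(q^2)+r_h\big)^\sharp,\qquad\|r_h\|_{-,h}=O(h).
$$
By the KP-II equation, $(\partial_t+i\omega)W-Q(W,W)=h^3(z_1+z_2)^\sharp$, where
$$
z_1=2i(\omega_h-\omega_0)\Pi_+q-r_h+\Pi_+\partial_X\big(q^2-\Pi(u^2)\big),\qquad z_2=\Pi_-\partial_X(q^2).
$$
Minkowski's inequality gives $\|h^3z^\sharp\|_*\lesssim\int\|z\|_{-,h}\,d\tau$. Since $u\in C([0,\tau_1];H^2)$, we can choose $\Lambda$ so that $z_1$ contributes at most $\sigma+O(h)$, and so that $\|f-\Pi f\|_{-,0}\le\sigma$ on $[0,\tau_1]$.

The term $z_2$ is nonresonant. Approximate it within $\sigma$, in the norm $\int_0^{\tau_1}\|\cdot\|_{-,0}\,d\tau$, by a function $z$ whose space-time Fourier transform lies in $C_c^\infty(\{\xi_1<0\})$. Then $h^3z^\sharp$ has spatial frequency $\sim h$ and $L^2_{t,x}$ norm $O(h^2)$. Its profile has time frequencies of size $\gtrsim h$. By (8.1) with $t_1=0$, its $\|\cdot\|_*$ norm is $O(h)$.

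The residual of $W$ therefore has norm $O(\sigma)$ for small $h$. The rescaled profile of $W$ is $\Pi f+O(h^2)$. Since $\sigma$ is arbitrary, Lemma 10 yields
$$
\lim_{h\to0}\sup_{0\le\tau\le\tau_1}\|f^h(\tau)-f(\tau)\|_{-,h}=0. \tag{8.2}
$$

By (7.1), the 2-variations of $f^h$ on $[0,\infty)$ in the norms $\|\cdot\|_{\pm,h}$ are bounded uniformly in $h$. By (8.2) and Fatou's lemma, $f$ has finite 2-variation in both norms $\|\cdot\|_{\pm,0}$. So $f(\tau)$ tends to a limit $f_\infty$ in both norms, and hence in $L^2$. In particular, $\{f(\tau):\tau\ge0\}$ is precompact in $L^2$.

**Step 2: large times.** Choose $g$ with $\hat g\in C_c^\infty(\{\xi_1>0\})$ and $\|g-f_\infty\|_{-,0}+\|g-f_\infty\|_2\le\sigma$. Put $Z=e^{-it\omega}\Sigma_hg$ and $t_1=h^{-3}\tau_1$, with $\tau_1\ge1$. We claim that, uniformly in $T$ and small $h$,
$$
\|1_{t\ge t_1}Q(Z,Z)\|_*\lesssim_g\tau_1^{-1/8}. \tag{8.3}
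$$
Let $Z_1,Z_2$ be the two factors in a term (2.2). By Lemma 2 and $\|\hat Z\|_1\lesssim_g h^2$,
$$
\|Z_j(t)\|_2\lesssim_gh^{1/2},\qquad\|Z_j(t)\|_\infty\lesssim_gh^2\langle\tau\rangle^{-1}. \tag{8.4}
$$
Write the output frequency as $\mu=h\mu'$, so that $\mu'\lesssim_g1$. The Fourier support of $P_\mu(Z_1Z_2)$ has area $O_g(\mu h^2)$. Hence
$$
\|P_\mu(Z_1Z_2)(t)\|_2\lesssim_gh^{5/2}\min(\mu'^{1/2},\langle\tau\rangle^{-1})\le h^{5/2}\mu'^{1/8}\langle\tau\rangle^{-3/4}.
$$
By Lemma 1, (8.1) applies to $P_\mu Q(Z,Z)$ with $M\sim_g\mu h^2$. It gives
$$
\mu^{-1/2}\|1_{t\ge t_1}P_\mu Q(Z,Z)\|_{V^*}\lesssim_g\mu'^{1/8}\big(\tau_1^{-1/4}+\langle\mu'\tau_1\rangle^{-1}\big).
$$
Summing over $\mu$ proves (8.3).

Choose $\tau_1$ so large that the left side of (8.3) is at most $\sigma$, and that $\|f(\tau)-f_\infty\|_{-,0}\le\sigma$ for $\tau\ge\tau_1$. Construct $W$ on $[0,t_1]$ as in Step 1, and continue it as a free wave for $t\ge t_1$.

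For small $h$, this free wave is within $O(\sigma)$ of $Z$ in $\dot H^{-1/2}$. By (3.7) and (8.3), its residual $-1_{t\ge t_1}Q(W,W)$ has $\|\cdot\|_*$ norm $O(\sigma)$. Lemma 10 now applies on every interval $[0,T]$. As $\sigma$ is arbitrary,
$$
\lim_{h\to0}\sup_{\tau\ge0}\|f^h(\tau)-f(\tau)\|_{-,h}=0. \tag{8.5}
$$

**Step 3: conclusion.** On $\{|\xi|_h\le\Lambda\}$, (8.5) gives convergence in $L^2$. On $\{|\xi|_h>\Lambda\}$, the $L^2$ norm of $f^h$ is $O(\Lambda^{-1/2})$, because $\|f^h\|_{+,h}=O(1)$. The $L^2$ norm of $f$ on that set tends to zero uniformly as $\Lambda\to\infty$, by precompactness. Hence $\sup_\tau\|f^h-f\|_2\to0$.

We have $U=(e^{-i\tau\omega_h}f^h)^\sharp$ and $\operatorname{Re}(e^{-i\tau\omega_h}f)=S_h(\tau)u(\tau)$. Since $\|n-\operatorname{Re}U\|_2\lesssim\delta=O(h)$,
$$
n^h=\operatorname{Re}(e^{-i\tau\omega_h}f^h)+O_{L^2}(h^{1/2}).
$$
The velocity $v^h$ is obtained from $\operatorname{Im}(e^{-i\tau\omega_h}f^h)$ by the bounded multiplier $i(\xi_1,h\xi_2)/|\xi|_h$, which tends to $(i\operatorname{sgn}\xi_1,0)$ almost everywhere. For $F$ with Fourier support in $\{\xi_1>0\}$, we have $i\operatorname{sgn}(D_X)\operatorname{Im}F=\operatorname{Re}F$. Precompactness of $\{f(\tau)\}$ now gives the first assertion of Theorem 2.

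The same precompactness and $\omega_h-\omega_0=O(h^2)$ show that $S_hu-u\to0$ in $L^2$, uniformly for $\tau\le o(h^{-2})$. Finally, for large $\tau$, the functions $S_hu$ and $u$ lie within $2\sigma$ in $L^2$ of $\operatorname{Re}e^{-i\tau\omega_h}g$ and $\operatorname{Re}e^{-i\tau\omega_0}g$, respectively. These are $O_g(\tau^{-1})$ in $L^\infty$, by (8.4) and its limit as $h\to0$. This proves the uniform convergence in $L^2+L^\infty$. $\square$
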